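# The Efficiency Bound for Synthetic Controls with Factors of Any Strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** I study inference on the average treatment effect for one treated unit in a linear factor model, when the numbers of controls, pre-treatment periods and post-treatment periods are comparable. In this setting, a factor too weak to be found by principal components can cause a bias as large as the standard error. I construct a confidence interval that is asymptotically valid uniformly over the strengths of the factors, whose number is unknown and may grow. It needs no instruments or sparsity, and it allows non-Gaussian, serially correlated shocks with unit-specific variances. I then derive the exact asymptotic efficiency bound under Gaussian white noise and show that the same interval attains it. The bound is determined by a matrix fixed-point equation. It implies that asymptotically normal estimation at the parametric rate is generically possible even when every factor is below the principal components threshold. In a leading case the efficient variance has a closed form.

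## 1 Introduction

The synthetic control method of Abadie and Gardeazabal (2003) and Abadie, Diamond and Hainmueller (2010) compares a treated unit with a weighted average of untreated units. It is usually justified by a linear factor model. Inference on the average treatment effect on the treated (ATT) is difficult because the weights form a high-dimensional and partially identified nuisance parameter. Fry (2025) obtains an asymptotically normal estimator by making the moment conditions orthogonal to the weights. His result for the factor model needs valid instruments and rules out weak factors. It also leaves efficiency open, since the nuisance parameters minimize only an upper bound on the variance. Two questions remain. Can inference be valid without knowing that the factors are strong? And how precisely can the ATT be estimated?

I answer both questions when the number of controls $J$ and the numbers of periods $T_0$ and $T_1$ before and after treatment grow proportionally. The main restriction is that the treated unit's loadings are not outliers among those of the controls. The procedure builds candidate time weights from most of the controls. It uses the remaining controls as placebos to measure the bias each candidate can have. Theorem 4.1 shows that the resulting interval is uniformly valid. Theorem 5.1, the main result, gives the minimax power envelope for a general configuration of strong and weak factors, and shows that the procedure attains it without knowing the configuration. The bound applies to all procedures that use the panel, including those that are told the number and strengths of the factors.

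Existing inference methods do not cover this case. Li (2020) keeps the number of controls fixed, and Chernozhukov, Wüthrich and Zhu (2018) need the bias to be stable over time. Arkhangelsky et al. (2021) require the treated block to be small relative to the number of controls. The imputation methods of Bai and Ng (2021), Choi and Yuan (2023) and Yan and Wainwright (2024) need the factors to dominate the noise, and the last of these proves optimality in that regime. Imbens and Viviano (2023) allow many weak factors, but restrict their dependence on either who is treated or when.

This paper also builds on the bias-aware inference of Donoho (1994) and Armstrong and Kolesár (2018). Armstrong, Weidner and Zeleneev (2022) apply it to a regression coefficient with weak factors. Alexopoulos (2026) applies it to the ATT, taking a bound on the imputation error as given. Zhu (2019) shows that intervals for one entry of a bounded low-rank matrix cannot adapt to an unknown number of weak factors. Adaptation is possible here because a factor that matters for the treated unit must also appear in the placebos. The idea that mean shifts help to locate weak factors appears in Lettau and Pelger (2020).

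The fixed-point equation below is a version of the state evolution for low-rank matrix estimation (Lesieur, Krzakala and Zdeborová 2017; Miolane 2017; Reeves 2020). That literature computes the Bayes error for estimating the factors. The new points here are that the equation gives the frequentist bound for a causal parameter, and that a uniformly valid interval attains the bound. The proofs borrow Gaussian conditioning (Bolthausen 2014; Bayati and Montanari 2011), the Fock space model of Gaussian matrices (Voiculescu 1991), and perturbation by side information (Montanari 2008; El Alaoui and Montanari 2022).

Section 2 gives the model and section 3 the estimator. Sections 4 and 5 establish validity and efficiency. Section 6 relates the results to other methods and states their limits. Proofs are in Appendix A.

## 2 Identification and Orthogonalization

Unit $0$ is treated and units $1,\dots,J$ are controls. Let $T=T_0+T_1$ and let $Y_i\in\mathbb R^T$ hold the outcomes of unit $i$. Let $P_0$ and $P_1$ project onto the pre- and post-treatment coordinates, and put $e=P_1\mathbf 1/\sqrt{T_1}$. I write $\|\cdot\|$ for the Euclidean and operator norms, $P_A$ for the projection onto a subspace or column space $A$, and $A^+$ for the pseudoinverse. The standard normal distribution function is $\Phi$ and its quantiles are $z_p$. A constant $C>1$ is fixed throughout, and limits are as $J\to\infty$.

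**Condition 1 (Linear Factor Model)** $C^{-1}\le J/T_b\le C$ for $b=0,1$, and
$$Y_i=\pi_i\mathbf 1+\gamma+F\mu_i+1\{i=0\}\tau+\epsilon_i,\qquad P_0\tau=0 .$$
The unit effects $\pi_i$, time effects $\gamma$, factors $F\in\mathbb R^{T\times R}$, loadings $\mu_i$ and dynamic treatment effects $\tau$ are nonrandom.

The parameter of interest is $\theta=e'\tau$, which is $\sqrt{T_1}$ times the ATT. I assume that $\mu_0$ is an affine combination of the control loadings. After absorbing means into the fixed effects and changing basis, there is then no loss in the normalization
$$\mathbf 1'F=0,\qquad \sum_{j=1}^J\mu_j=0,\qquad \frac1J\sum_{j=1}^J\mu_j\mu_j'=I .$$

**Condition 2 (Loadings)**

1. Some $\delta\in\mathbb R^J$ satisfies $\sum_j\delta_j=1$, $\sum_j\delta_j\mu_j=\mu_0$ and $\|\delta\|^2\le(1+\kappa^2)/J$.
2. $1+\|\mu_j\|^2\le J^{1/3}$ for $j=1,\dots,J$.

The weights of smallest norm are $\delta_j=(1+\mu_0'\mu_j)/J$, so the first part is equivalent to $\|\mu_0\|\le\kappa$. That is, the treated unit lies within Mahalanobis distance $\kappa$ of the average control. The second part implies $R+1\le J^{1/3}$. Nothing restricts the size or the time paths of the factors.

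**Condition 3 (Shocks)** $\epsilon_{it}=\sum_{s\ge0}\psi_{is}\nu_{i,t-s}$, where the $\nu_{it}$ are independent across $i$ and $t$, with mean zero, variance one and $E\nu_{it}^4\le C$. Also $\sum_s(1+s)|\psi_{is}|\le C$ and $\Omega_i:=\operatorname{Var}(\epsilon_i)\succeq I/C$.

Let $\mathcal P_J(\kappa)$ be the set of models satisfying Conditions 1–3.

Call $c\in\mathbb R^T$ a *contrast* if $P_1c=e$ and $\mathbf 1'c=0$. The moment $c'(Y_0-\sum_j\delta_jY_j)-\theta$ is orthogonal to weights that sum to one exactly when $F'c=0$. I therefore call
$$B(c)=\|F'c\|$$
the *imbalance* of $c$. With equal weights on the controls, the bias of the moment is at most $\kappa B(c)$. Moreover, $B(c)^2$ is the cross-sectional variance of the expected placebo estimates $E[c'Y_j]$. So the imbalance can be estimated even when the factors cannot.

## 3 Estimation of Weights

Draw a random validation set $\mathcal H$ of $h=\lceil J/\log J\rceil$ controls, and let $\mathcal I$ be the remaining controls. Bars denote averages over these sets. Let $X$ be the $|\mathcal I|\times T$ matrix of outcomes in $\mathcal I$, with row and column means removed.

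Let $\mathcal K_0$ be spanned by $\mathbf 1$ and the first $\lceil J^{1/3}\rceil$ right singular vectors of $X$. Define
$$\mathcal K_{l+1}=P_0\mathcal K_l+P_1\mathcal K_l+X'X\mathcal K_l .$$
This is a two-period version of the Krylov spaces of partial least squares (Helland 1988). With $\bar l=\lceil\log\log J\rceil$, the candidate contrasts are
$$\mathcal C=\{c=e-\lambda:\ \lambda\in P_0\mathcal K_{\bar l},\ \mathbf 1'c=0\}.$$
Their span $\mathcal V$ has dimension $d=O(J^{1/3}\log^2J)$.

To estimate the covariances of the shocks, let $\Pi$ project onto $P_0\mathcal K_0$. For $i\in\mathcal H\cup\{0\}$, put $\hat\epsilon_i=(P_0-\Pi)(Y_i-\bar Y_{\mathcal I})$. Let $\hat\Omega_i$ be the positive semidefinite $T\times T$ Toeplitz matrix whose entry at lag $s\geq 0$ is
$$\Big(1-\frac{s}{\lceil\log J\rceil}\Big)_+\ \frac1{T_0}\sum_{t=1}^{T_0-s}\hat\epsilon_{it}\hat\epsilon_{i,t+s}.$$
Write $\hat\Omega_{\mathcal H}$ and $\Omega_{\mathcal H}$ for the averages of $\hat\Omega_j$ and $\Omega_j$ over $\mathcal H$. Let $\hat S=h^{-1}\sum_{j\in\mathcal H}(Y_j-\bar Y_{\mathcal H})(Y_j-\bar Y_{\mathcal H})'$. The estimated imbalance is given by
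$$\hat B(c)^2=c'\big[P_{\mathcal V}(\hat S-\hat\Omega_{\mathcal H})P_{\mathcal V}\big]_+c,$$
where $[\cdot]_+$ replaces negative eigenvalues by zero.

Given a constant $z>0$, choose the contrast by the convex program
$$\hat c\in\arg\min\Big\{\kappa\hat B(c)+z\,(c'\hat\Omega_{\mathcal H}c)^{1/2}:\ c\in\mathcal C,\ \|c\|_\infty\le1/\log J\Big\}.\tag{1}$$
The difference-in-differences contrast is feasible for large $J$. Note that $\hat c$ does not use the treated unit's outcomes.

**Lemma 3.1 (Placebo Estimation of the Imbalance)** Let $\kappa>0$ be fixed or let $\kappa=\log\log J$. Along any sequence in $\mathcal P_J(\kappa)$, and uniformly over $c\in\mathcal V$:

1. $\|\hat\Omega_0-\Omega_0\|+\|\hat\Omega_{\mathcal H}-\Omega_{\mathcal H}\|=O_p(1/\log J)$.
2. $|\hat B(c)-B(c)|\le O_p(J^{-1/7})B(c)+O_p((\log J)^{-1/2})\|c\|$.
3. $|c'(\bar Y_{\mathcal H}-\gamma)|\le O_p(J^{-1/7})(B(c)+\|c\|)$.

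## 4 Inference

Define the estimator, its standard error and its bias bound by
$$\hat\theta=\hat c'(Y_0-\bar Y_{\mathcal H}),\qquad \hat\sigma=(\hat c'\hat\Omega_0\hat c)^{1/2},\qquad \bar B=\kappa(1+1/\log J)\hat B(\hat c).$$

**Theorem 4.1 (Uniform Validity)** Fix $z>0$ and $\alpha\in(0,1)$. Let $\kappa>0$ be fixed or let $\kappa=\log\log J$. For either choice of sign,
$$\limsup_{J\to\infty}\ \sup_{\mathcal P_J(\kappa)}\ P\big(\pm(\hat\theta-\theta)>\bar B+z_{1-\alpha}\hat\sigma\big)\le\alpha .$$

Thus
$$\hat\theta\pm(\bar B+z_{1-\alpha/2}\hat\sigma)\tag{2}$$
is a uniformly valid interval for $\theta$, with asymptotic error at most $\alpha/2$ in each tail. Dividing by $\sqrt{T_1}$ gives an interval for the ATT. For this interval I use $z=z_{1-\alpha/2}$ in (1).

## 5 The Efficiency Bound

### 5.1 Regular Sequences

As is customary, efficiency is assessed in a smaller model than validity. The procedure is scale equivariant, so I set the shock variance to one.

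**Condition 4 (Regular Sequence)**

1. The shocks are independent $N(0,1)$, and $J/T_b\to\rho_b$ for $b=0,1$.
2. $F=(F^s,F^w)$ has fixed numbers $r\ge0$ of strong columns and $q\ge0$ of weak columns, with $F^{s\prime}F^w=0$. The smallest singular value of $F^s$ diverges, and $\|F^w\|$ is bounded.
3. Let $W=(\mathbf 1/\sqrt T,W^s)$, where $W^s$ is an orthonormal basis for the columns of $F^s$. The smallest singular values of $P_0W$ and $P_1W$ are bounded away from zero. The projection onto the columns of $P_0(\mathbf 1,F)$ has largest diagonal entry $o(1/\log^2J)$.
4. The limits in (3) below exist.

When $R$ is fixed, diagonalizing $F'F$ gives a split as in part 2 along a subsequence. The strong factors may diverge at any rates. Part 3 says that they are strong in both periods, and that no single pre-treatment date dominates.

Let $\mathcal N$ be spanned by the columns of $P_0W$ and $P_1W$. Let $\mathcal S_b$ consist of the vectors supported on period $b$ and orthogonal to $W$, so that $\mathbb R^T=\mathcal N\oplus\mathcal S_0\oplus\mathcal S_1$. The shortest contrast that balances the strong factors is
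$$c^o=e-P_0W(W'P_0W)^{-1}W'e\ \in\mathcal N .$$
The limits are
$$\|c^o\|^2\to v,\qquad F^{w\prime}c^o\to g,\qquad F^{w\prime}P_{\mathcal N}F^w\to\Delta,\qquad F^{w\prime}P_{\mathcal S_b}F^w\to\Sigma_b .\tag{3}$$
The contrast $c^o$ has limiting variance $v$ and leaves the imbalance $g$ in the weak factors.

Write $\vartheta=(\rho_0,\rho_1,v,g,\Delta,\Sigma_0,\Sigma_1)$. Let $\mathcal R(\vartheta,\kappa)$ be the set of regular sequences with limit $\vartheta$ that lie in $\mathcal P_J(\kappa)$ for large $J$. I only consider $\vartheta$ for which this set is nonempty.

### 5.2 The Bound and Its Attainment

For positive semidefinite $q\times q$ matrices $M$, define
$$G_b(M)=\Sigma_b-\Sigma_b^{1/2}\big(I+\rho_b\Sigma_b^{1/2}M\Sigma_b^{1/2}\big)^{-1}\Sigma_b^{1/2},$$
$$\Psi(M)=I-\big(I+\Delta+G_0(M)+G_1(M)\big)^{-1}.$$
These maps are continuous, monotone and concave in the semidefinite order. Hence the iterates $\Psi^l(0)$ increase to a fixed point $M^*$. Put
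$$\Gamma=G_0(M^*),\qquad \ell(z)=\min_{a\in\mathbb R^q}\Big\{\kappa\|g-\Gamma a\|+z\,(v+a'\Gamma a)^{1/2}\Big\}.\tag{4}$$
Informally, $M$ is the share of the weak loadings that has been learned, and $G_b(M)$ is the part of the period-$b$ factor variation that this reveals. Knowing the factors in turn reveals more about the loadings. The matrix $\Gamma$ is the pre-treatment variation that is eventually recovered.

**Theorem 5.1 (Efficiency Bound)** Fix $\kappa,z>0$, $\alpha\in(0,1)$ and $\theta_0$, and write $\mathcal R=\mathcal R(\vartheta,\kappa)$.

1. Along every sequence in $\mathcal R$,
$$\bar B+z\hat\sigma\le\ell(z)+o_p(1).$$
If also $\theta=\theta_0+2\ell(z)$, then the test that rejects when $\hat\theta-\bar B-z_{1-\alpha}\hat\sigma>\theta_0$ has power at least $\Phi(2z-z_{1-\alpha})-o(1)$.
2. Take any test with asymptotic level $\alpha$ along every sequence in $\mathcal R$ with $\theta=\theta_0$. There is a sequence in $\mathcal R$ with $\theta=\theta_0+2\ell(z)$ along which its power is at most $\Phi(2z-z_{1-\alpha})+o(1)$.
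3. Suppose that, along every sequence in $\mathcal R$, an interval for $\theta$ has asymptotic error at most $\alpha/2$ in each tail and half-length at most $\ell'+o_p(1)$. Then $\ell'\ge\ell(z_{1-\alpha/2})$. The interval (2) attains this value.

As $z$ varies, parts 1 and 2 trace out the minimax power envelope. The competitors in parts 2 and 3 may depend on $\vartheta$ and need only be valid at that $\vartheta$. The interval (2) does not depend on $\vartheta$ and is valid over all of $\mathcal P_J(\kappa)$. Uniformity over factor structures therefore has no first-order cost.

The theorem also gives a variance bound of the classical kind. Define
$$V^*=v+g'\Gamma^+g$$
if $g\in\operatorname{range}(\Gamma)$, and $V^*=\infty$ otherwise.

**Corollary 5.1 (Efficient Variance)**

1. $V^*<\infty$ if and only if $g\in\operatorname{range}(\Sigma_0)$. In that case $\ell(z)\le z\sqrt{V^*}$, with equality whenever $\kappa\sqrt{V^*}\ge z\|\Gamma^+g\|$.
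2. If an estimator satisfies $\tilde\theta-\theta\overset d\to N(0,V)$, with $V>0$, along every sequence in $\mathcal R(\vartheta,\kappa)$ for some $\kappa>0$, then $V\ge V^*$.
3. Suppose $\Gamma$ is nonsingular or $q=0$, and run the procedure with $\kappa=\log\log J$. Along every sequence in $\mathcal R(\vartheta,\kappa')$, for any fixed $\kappa'$,
$$(\hat\theta-\theta)/\hat\sigma\overset d\to N(0,1),\qquad \bar B+z\hat\sigma\le z\sqrt{V^*}+o_p(1).$$
In particular, $\hat\sigma^2\le V^*+o_p(1)$.

The matrix $\Gamma$ is nonsingular if, for example, $\Sigma_0$ has distinct positive eigenvalues and $g$ is orthogonal to none of its eigenvectors (Lemma A1). This places no lower bound on the strength of the factors.

If the factors were observed, the shortest exactly balanced contrast would have variance $v+g'\Sigma_0^{-1}g$ when $\Sigma_0$ is nonsingular. The whole cost of not observing them is thus to replace $\Sigma_0$ by $\Gamma$. The next result makes this cost explicit.

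**Proposition 5.1 (Closed Form)** Suppose $g\in\operatorname{range}(\Sigma_0)$. Let $s_1,\dots,s_p$ be the distinct eigenvalues of $\Sigma_0$ whose eigenspaces are not orthogonal to $g$, and let $g_k$ be the length of the projection of $g$ onto the $k$th eigenspace. Then
$$V^*\le v\prod_{k=1}^p\max\Big\{1,\frac1{\rho_0s_k^2}\Big\}\ \exp\Bigg\{\frac1{2\pi}\int_0^{2\pi}\log\Big(1+\sum_{k=1}^p\frac{g_k^2(1+\rho_0s_k)}{v\,|1-\sqrt{\rho_0}\,s_k\mathrm e^{\mathrm it}|^2}\Big)dt\Bigg\}.$$
Equality holds if $\Sigma_1=0$ and $\Delta=gg'/v$. This includes the case where $r=0$ and the factors are constant after treatment.

The value $\rho_0s^2=1$ is the threshold below which principal components of the pre-treatment panel fail to recover a factor (see Onatski 2012). A relevant factor below it multiplies the efficient variance by $1/(\rho_0s^2)$, but does not change the rate of convergence.

For example, take $J=T_0=T_1$, no strong factors, and one weak factor with $\Sigma_0=1/2$, $\Sigma_1=0$ and $g=1$. Difference-in-differences has variance $2$ and bias $\mu_0$. Observing the factor would allow unbiased estimation with variance $4$. The efficient variance is $8+4\sqrt3$.

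## 6 Connection to Existing Methods

Up to scale, the estimators of Fry (2025) and Arkhangelsky et al. (2021) have the form $c'(Y_0-\sum_j\hat\delta_jY_j)$. In the former, the pre-treatment part of $c$ is a linear combination of instruments. From that viewpoint, $P_0\mathcal K_{\bar l}$ is a set of asymptotically optimal instruments built from the controls. Theorem 5.1 shows that once these are used, estimating $\delta$ cannot improve the first-order minimax performance. Post-treatment control outcomes matter beyond their averages, since $\Sigma_1$ enters $\Psi$.

**Remark 6.1 (Simplex Constraints)** In the proof of the lower bound, $\mu_0$ is bounded and the empirical distribution of the control loadings converges in probability to a standard normal. So $\mu_0$ lies in their convex hull with probability tending to one. Part 2 of Corollary 5.1 therefore remains true if one also assumes that weights in the simplex reproduce $\mu_0$.

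The results have limits. Shocks must be independent across units. Efficiency is proved only for Gaussian white noise, a fixed number of factors and unrestricted dynamic effects. The case where $J$ grows much faster than $T$, which Fry (2025) handles using sparsity, is not covered. Finally, the tuning sequences were chosen for the asymptotic theory, and I make no claim about their performance in small panels.

## Appendix A

**Proof of Lemma 3.1:** Put $\eta=J^{-1/7}$ and $x_j=(1,\mu_j')'$. Sampling without replacement has no more variance than sampling with replacement, so
$$E\Big\|h^{-1}\sum_{j\in\mathcal H}x_jx_j'-I\Big\|_F^2\le J^{2/3}/h.\tag{5}$$
The same bound holds for the average over $\mathcal I$.

Condition 3 gives $\|\Omega_i\|=O(1)$ and $E(u'\epsilon_i)^4=O(\|u\|^4)$. Let $V$ be an orthonormal basis of $\mathcal V$. Given the split and $X$, the vectors $w_j=V'\epsilon_j$, $j\in\mathcal H$, are independent with mean zero. Hence
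$$E\Big\|h^{-1}\sum_{\mathcal H}w_jw_j'-V'\Omega_{\mathcal H}V\Big\|_F^2=O(d^2/h),\qquad E\Big\|h^{-1}\sum_{\mathcal H}x_jw_j'\Big\|_F^2=O(dJ^{1/3}/h).$$
All three bounds are $o(\eta^2)$. For $c\in\mathcal V$ we have $c'(Y_j-\gamma)=\mu_j'F'c+c'\epsilon_j$. The bounds therefore give part 3, and also
$$c'\hat Sc=B(c)^2+c'\Omega_{\mathcal H}c+O_p(\eta)\big(B(c)^2+\|c\|^2\big)\tag{6}$$
uniformly on $\mathcal V$.

For part 1, let $\mathcal E$ be the matrix of shocks in $\mathcal I$. Then $E\|\mathcal E\|^4\le E\|\mathcal E\mathcal E'\|_F^2=O(J^3)$. The mean of $X$ has rank at most $J^{1/3}$, so $\|X(I-P_{\mathcal K_0})\|\le\|\mathcal E\|$. The mean of $X$ times $I-P_{\mathcal K_0}$ thus has norm at most $2\|\mathcal E\|$. By (5), this gives $\|(I-P_{\mathcal K_0})F\|^2=O_p(J^{1/2})$.

The projection $P_0-\Pi$ annihilates $\mathcal K_0$, and
$$\hat\epsilon_i-P_0\epsilon_i=(P_0-\Pi)F(\mu_i-\bar\mu_{\mathcal I})-\Pi\epsilon_i-(P_0-\Pi)\bar\epsilon_{\mathcal I}.$$
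The three terms have squared norms $O_p(J^{5/6})$, $O_p(J^{1/3})$ and $O_p(1)$, both for $i=0$ and on average over $\mathcal H$. The second bound uses the independence of $\Pi$ and $\epsilon_i$. By Cauchy–Schwarz, replacing $\hat\epsilon_i$ by $P_0\epsilon_i$ changes the sample autocovariances in $\hat\Omega_0$ and $\hat\Omega_{\mathcal H}$ by $O_p(J^{-1/12})$, uniformly in the lag.

The sample autocovariances of $P_0\epsilon_i$ are quadratic forms in the innovations, and have variance $O(1/J)$. The true autocovariances $\omega_i(s)$ satisfy $\sum_ss|\omega_i(s)|=O(1)$, so the absolute biases sum over all lags to $O(1/\log J)$. The norm of a Toeplitz matrix is at most the sum over lags of its absolute entries. Part 1 follows.

By part 1 and (6), on $\mathcal V$ we have
$$c'(\hat S-\hat\Omega_{\mathcal H})c=(1+O_p(\eta))B(c)^2+O_p(1/\log J)\|c\|^2.$$
The negative eigenvalues of this form are $O_p(1/\log J)$, so $\hat B(c)^2$ has the same expansion. Taking square roots gives part 2. ∎

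**Proof of Theorem 4.1:** It suffices to work along an arbitrary sequence in $\mathcal P_J(\kappa)$. Write
$$\hat\theta-\theta=\hat c'\epsilon_0+\mu_0'F'\hat c-\hat c'(\bar Y_{\mathcal H}-\gamma).\tag{7}$$
We have $\|\mu_0\|\le\kappa$, $J^{-1/7}=o(1/\log J)$ and $\kappa=o(\sqrt{\log J})$. So by Lemma 3.1, the last two terms together are at most $\bar B+o_p(1)\|\hat c\|$ in absolute value.

Let $\sigma^2=\hat c'\Omega_0\hat c$. Then $\sigma^2\ge\|\hat c\|^2/C\ge1/C$, and $\hat\sigma/\sigma\overset p\to1$. Given the split and the controls, $\hat c'\epsilon_0$ is a weighted sum of independent innovations with weights at most $C\|\hat c\|_\infty\le C/\log J$. The Berry–Esseen theorem gives $\hat c'\epsilon_0/\sigma\overset d\to N(0,1)$, and the result follows. ∎

**The reduced experiment.** Both halves of Theorem 5.1 reduce to observing
$$X_*=UD'+Z_*,\qquad X_b=UF_b'+Z_b\quad(b=0,1).\tag{8}$$
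Here $U$ is $N\times q$, $F_b$ is $n_b\times q$, and $N/n_b\to\rho_b$. The noise entries are independent $N(0,1/N)$ and independent of $(U,F_0,F_1)$. In probability, $U'U\to I$ and $F_b'F_b\to\Sigma_b$. The matrix $D$ is nonrandom and of fixed size, with $D'D\to\Delta$.

In each application, $D$, $F_0$ and $F_1$ are the coordinates of $F^w$ in orthonormal bases of $\mathcal N\cap W^\perp$, $\mathcal S_0$ and $\mathcal S_1$. Since $D'D$ converges, the first basis can be chosen so that $D$ converges. Write $\Gamma_l=G_0(\Psi^l(0))$, which increases to $\Gamma$, and $\mathcal G=\operatorname{range}(M^*)$.

**Proof of Theorem 5.1, part 1:**

*Step 1: removing the strong factors.* Let $N=|\mathcal I|-1-r$ and write $\bar X=X/\sqrt N=U^sF^{s\prime}+A$. Here $U^s$ holds the demeaned strong loadings divided by $\sqrt N$. By (5), $U^{s\prime}U^s\overset p\to I$. Since the shocks are Gaussian and $F^w$ is bounded, $\|A\|=O_p(1)$.

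Let $\hat Q$ and $\hat P$ project onto the first $r$ left and right singular vectors of $\bar X$. The matrix $\bar X(I-\hat P)=(I-\hat Q)\bar X$ has norm at most $\|A\|$. Thus $U^sF^{s\prime}(I-\hat P)$ and $(I-\hat Q)U^sF^{s\prime}$ have norms at most $2\|A\|$. Since $F^s$ diverges, $\hat P-P_{W^s}$ and $\hat Q-P_{U^s}$ are $o_p(1)$. Also
$$(I-\hat Q)U^sF^{s\prime}(I-\hat P)=\big[(I-\hat Q)U^sF^{s\prime}\big]P_{W^s}(I-\hat P)=o_p(1).$$
Therefore, in operator norm,
$$\bar X(I-\hat P)=A^\circ+o_p(1),\qquad A^\circ:=(I-P_{U^s})A(I-P_W).$$
In an orthonormal basis of the vectors orthogonal to $\mathbf 1$ and $U^s$, the matrix $A^\circ$ is $(X_*,X_0,X_1)$ from (8). The convergence $U'U\overset p\to I$ follows from (5).

*Step 2: finding a good candidate.* Call a stochastically bounded sequence in $\mathbb R^T$ *reachable* if its distance to $\mathcal K_l$ is $o_p(1)$ for some fixed $l$. Reachable sequences are closed under bounded linear combinations and under $P_0$ and $P_1$. They are also closed under $A^{\circ\prime}A^\circ$, because $\bar X'\bar X(I-\hat P)$ maps $\mathcal K_l$ into $\mathcal K_{l+1}$.

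The columns of $\hat W=(\mathbf 1/\sqrt T,\hat PW^s)$ lie in $\mathcal K_0$, and $\hat W-W=o_p(1)$. By part 3 of Condition 4, every bounded sequence in $\mathcal N$ is then reachable. So reachable sequences are closed under $P_{\mathcal S_b}$ too. It follows that every vector obtained from a column of $X_*$ by a fixed product of the $X_b$ and $X_b'$, ending with multiplication by $X_0'$, is reachable.

By Lemma A2, for each $l$ there is thus a matrix $\hat F_l$ with reachable columns in $\mathcal S_0$, such that $F^{w\prime}\hat F_l$ and $\hat F_l'\hat F_l$ converge in probability to $\Gamma_l$. Approximate $e-c^o$ and the columns of $\hat F_l$ by elements of $P_0\mathcal K_{\bar l}$. This gives $\tilde c(a)=c^o-\hat F_la+o_p(1)$, affine in $a$. Set
$$c(a)=\tilde c(a)-P_0\hat W(W'P_0\hat W)^{-1}W'\tilde c(a).$$
The correction is $o_p(1)$, and it makes $W'c(a)=0$ exactly. Hence $c(a)\in\mathcal C$ with probability tending to one, and
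$$F^{s\prime}c(a)=0,\qquad F^{w\prime}c(a)\overset p\to g-\Gamma_la,\qquad\|c(a)\|^2\overset p\to v+a'\Gamma_la.\tag{9}$$
Let $c^*$ minimize $\kappa B(c)+z\|c\|$ over $\mathcal C$. It is unique because the norm is strictly convex on $\mathcal C$. Letting $l\to\infty$ in (9) gives $\kappa B(c^*)+z\|c^*\|\le\ell(z)+o_p(1)$.

*Step 3: the sup-norm constraint.* Consider rotations of the space of pre-treatment vectors orthogonal to $(\mathbf 1,F)$. They preserve the law of $X$, and $c^*$ is equivariant under them. So the component of $c^*$ in this space is rotationally invariant, and its largest coordinate is $O_p(\sqrt{\log J/J})$. The remaining pre-treatment component has coordinates $o(1/\log J)\|c^*\|$ by part 3 of Condition 4. Thus $c^*$ is feasible in (1) with probability tending to one.

*Step 4: conclusion.* By Lemma 3.1, the objective in (1) equals $(1+o_p(1))(\kappa B(c)+z\|c\|)$ uniformly on $\mathcal C$. Hence
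$$\kappa B(\hat c)+z\|\hat c\|\le\ell(z)+o_p(1).$$
Also $\bar B=\kappa B(\hat c)+o_p(1)$ and $\hat\sigma=\|\hat c\|+o_p(1)$, which gives the first claim. If $\theta=\theta_0+2\ell(z)$, then (7) gives
$$\hat\theta-\bar B-\theta_0\ge\hat c'\epsilon_0+2z\|\hat c\|-o_p(1).$$
The power bound follows because $\hat c'\epsilon_0/\|\hat c\|$ is standard normal. ∎

**Proof of Theorem 5.1, parts 2 and 3:** Write $\ell=\ell(z)$.

*Step 1: the least favorable loading.* Let $a$ attain the minimum in (4) and put $s=(v+a'\Gamma a)^{1/2}$. The first-order condition gives a vector $u$ with
$$\|u\|\le1,\qquad u'(g-\Gamma a)=\|g-\Gamma a\|,\qquad\kappa\Gamma u=z\Gamma a/s.$$
By Lemma A1, $g$ and the range of $\Gamma$ lie in $\mathcal G$. So $u$ can be replaced by its projection onto $\mathcal G$. Put $m=-\kappa u$. Then $\ell+g'm=zv/s$ and $m'\Gamma m=z^2a'\Gamma a/s^2$. Therefore
$$(\ell+g'm)^2/v+m'\Gamma m=z^2.\tag{10}$$

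*Step 2: a prior on the controls.* Take any sequence in $\mathcal R$. Apply a Haar rotation of $\mathbf 1^\perp\subset\mathbb R^J$ to the matrix of control loadings. Apply independent Haar rotations of $\mathcal S_0$ and $\mathcal S_1$ to $F^w$. These rotations preserve the normalization, $F^s$, $F'F$, $W$, $c^o$ and all quantities in (3).

After rotation, $\max_j\|\mu_j\|^2=O_p(\log J)$. The column space of $P_0(\mathbf 1,F)$ is the orthogonal sum of that of $P_0W$ and a uniformly random subspace of $\mathcal S_0$ of dimension at most $q$. The projection onto the latter has largest diagonal entry $O_p(\log J/J)$. So there are sets of rotations, of probability tending to one, from which every selection satisfies part 2 of Condition 2 and Condition 4 with limit $\vartheta$.

*Step 3: two hypotheses for the treated unit.* Let $\mathcal M$ be spanned by $e$ and the columns of $P_0W$. Put $P=P_0+ee'=P_{\mathcal M}+P_{\mathcal S_0}$. The columns of $PW$ span the orthogonal complement of $c^o$ in $\mathcal M$, and the singular values of $PW$ are bounded away from zero. Since $e'c^o=1$, there is a bounded vector $x$ with
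$$\ell e+PWx+P_{\mathcal M}F^wm=\frac{\ell+c^{o\prime}F^wm}{\|c^o\|^2}\,c^o=:w.$$
Neither $x$ nor $w$ depends on the rotations.

Write $Wx=\pi\mathbf 1+F^sm^s$. Then $m^s\to0$, so there are $t_J\to1$ with $t_J\|(m^s,m)\|\le\kappa$. The two hypotheses are
$$\pi_0=\pm t_J\pi,\qquad\mu_0=\pm t_J(m^s,m),\qquad\tau=(\theta_0+\ell\pm\ell)e-(I-P)F\mu_0 .$$
They have $\theta=\theta_0$ for the minus sign and $\theta=\theta_0+2\ell$ for the plus sign. The controls have the same law under both, and
$$Y_0-\gamma-(\theta_0+\ell)e=\pm\big(w+P_{\mathcal S_0}F^wm\big)+\epsilon_0+o(1),$$
where the remainder tends to zero in norm uniformly over rotations.

*Step 4: the limiting testing problem.* Give the statistician the controls' strong loadings, the controls' fixed effects and $F^s$. After subtracting the known terms, the control panel consists of (8), with $N=J-1-r$, and independent noise. The prior is the one in Lemma A4.

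By that lemma, the joint law of the data changes by $o(1)$ in total variation if $P_{\mathcal S_0}F^wm$ is replaced by a function $\xi\in\mathcal S_0$ of the control data, where $\|\xi\|^2\overset p\to m'\Gamma m$. After this replacement, and given the control data, the hypotheses are two Gaussian shifts at distance $2(\|w\|^2+\|\xi\|^2)^{1/2}$. By (10), this distance converges in probability to $2z$.

A test as in part 2 has prior-average rejection probability at most $\alpha+o(1)$ under the null. Otherwise we could select rotations from the sets in Step 2 along which its level fails. By the Neyman–Pearson lemma, its prior-average power is at most $\Phi(2z-z_{1-\alpha})+o(1)$. Now select, for each $J$, a rotation from those sets at which the power is at most its conditional average over the set. This proves part 2.

For part 3, suppose $\ell'<\ell(z_{1-\alpha/2})$. The function $\ell$ is concave and hence continuous on $(0,\infty)$, so $\ell'<\ell(z)$ for some $z<z_{1-\alpha/2}$. Reject $\theta=\theta_0$ when the lower endpoint of the interval exceeds $\theta_0$. This test has asymptotic level $\alpha/2$. At $\theta=\theta_0+2\ell(z)$, its power is at least $1-\alpha/2-o(1)$ along every sequence in $\mathcal R$. This contradicts part 2, because $\Phi(2z-z_{1-\alpha/2})<1-\alpha/2$. Attainment follows from part 1 and Theorem 4.1. ∎

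**Proof of Corollary 5.1:** By Lemma A1, $g\in\mathcal G$, the space $\mathcal G$ is invariant under $\Sigma_0$, and $\operatorname{range}(\Gamma)=\Sigma_0\mathcal G$. So $g\in\operatorname{range}(\Gamma)$ exactly when $g\in\operatorname{range}(\Sigma_0)$. In that case, taking $a^*=\Gamma^+g$ in (4) gives $\ell(z)\le z\sqrt{V^*}$. For every $a$, Cauchy–Schwarz gives
$$\sqrt{V^*}\,(v+a'\Gamma a)^{1/2}\ge v+a'\Gamma a^*=V^*-a^{*\prime}(g-\Gamma a).$$
This gives equality under the stated condition, and proves part 1.

For part 2, apply part 2 of Theorem 5.1 to the test that rejects when $\tilde\theta>\theta_0+z_{1-\alpha}\sqrt V$. It gives $\sqrt V\ge\ell(z)/z$ for all $z>0$. As $z\downarrow0$, the right side tends to $\sqrt{V^*}$. This follows from part 1 if $V^*<\infty$. If $V^*=\infty$, it follows because $\ell(z)$ stays bounded away from zero.

For part 3, $\Gamma_l$ is nonsingular for large $l$. The map $a\mapsto F^{w\prime}c(a)$ in (9) is affine, so with probability tending to one it has a zero, and this zero converges in probability to $\Gamma_l^{-1}g$. Thus $\mathcal C$ contains a contrast with $B(c)=0$ and $\|c\|^2\overset p\to v+g'\Gamma_l^{-1}g$. Steps 3 and 4 in the proof of part 1 of Theorem 5.1 also apply with $\kappa=\log\log J$. They give
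$$\kappa B(\hat c)+z\|\hat c\|\le z\sqrt{V^*}+o_p(1),$$
and the same bound for $\bar B+z\hat\sigma$. Hence $B(\hat c)\overset p\to0$. Since $\mu_0$ is bounded, normality follows from (7). ∎

**Proof of Proposition 5.1:** Replacing $(\Delta,\Sigma_1)$ by $(gg'/v,0)$ can only decrease $\Psi$, and hence $\Gamma$. Since $V^*=v+\sup_a(2a'g-a'\Gamma a)$, it suffices to prove equality in this case.

By the range identities in the proof of Lemma A1, $\mathcal G$ is then spanned by $g,\Sigma_0g,\Sigma_0^2g,\dots$. Restrict all matrices to $\mathcal G$, where $\Sigma_0$ has eigenvalues $s_1,\dots,s_p>0$. Put
$$\Theta=\Gamma^{-1},\quad u=g/\sqrt v,\quad A=\rho_0^{-1/2}\Sigma_0^{-1},\quad Q=\Sigma_0^{-1}+A^2,$$
and let $\omega=1+u'\Theta u=V^*/v$ and $y=A\Theta u/\omega$. We have $\Theta=\Sigma_0^{-1}+A(M^*)^{-1}A$ and $(M^*)^{-1}=I+(\Gamma+uu')^{-1}$. Therefore
$$\Theta=Q+A\Theta A-\omega yy'=Q+yy'+(A-yu')\Theta(A-yu')'.$$
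This is the Riccati equation of a Kalman filter, and I use the usual factorization (Anderson and Moore 1979). Since $\Theta$ and $Q$ are positive definite, the second expression shows that the eigenvalues of $A-yu'$ lie inside the unit circle.

For $|w|=1$,
$$\Theta-A\Theta A=(w-A)\Theta(\bar w-A)+(w-A)\Theta A+A\Theta(\bar w-A).$$
Substitute this into $Q=\Theta-A\Theta A+\omega yy'$. Multiply by $u'(w-A)^{-1}$ on the left and $(\bar w-A)^{-1}u$ on the right. For $w\neq1$ this gives
$$1+u'(w-A)^{-1}Q(\bar w-A)^{-1}u=\omega\,\big|1+u'(w-A)^{-1}y\big|^2=\omega\left|\frac{\det(w-A+yu')}{\det(w-A)}\right|^2.$$
At $w=\mathrm e^{\mathrm it}$, the left side is the argument of the logarithm in the proposition. Take logarithms and average over the circle. The average of $\log|w-\lambda|$ is $\log\max\{1,|\lambda|\}$, which gives the formula. ∎

**Lemma A1 (The Fixed Point)** The space $\mathcal G$ contains $g$ and the range of $\Delta$, and it is invariant under $\Sigma_0$ and $\Sigma_1$. Also $\operatorname{range}(\Gamma)=\Sigma_0\mathcal G$. If $0\preceq M\preceq\Psi(M)$, then $m'G_0(M)m\le m'\Gamma m$ for all $m\in\mathcal G$.

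**Proof:** From the definitions, $\operatorname{range}G_b(M)=\Sigma_b\operatorname{range}(M)$ and
$$\operatorname{range}\Psi(M)=\operatorname{range}(\Delta)+\Sigma_0\operatorname{range}(M)+\Sigma_1\operatorname{range}(M).$$
Also $\Delta\succeq gg'/v$, because $c^o\in\mathcal N$. Taking $M=M^*$ proves the claims about ranges. It follows that $\Psi$ and $G_0$ act blockwise on matrices that are block diagonal for $\mathcal G\oplus\mathcal G^\perp$.

On $\mathcal G$, choose $t\ge1$ with $I\preceq tM^*$. The map $\Psi^l$ is monotone and concave and fixes $M^*$. So on $\mathcal G$,
$$\Psi^l(I)\preceq\Psi^l(tM^*)\preceq tM^*-(t-1)\Psi^l(0)\to M^*.$$
If $M\preceq\Psi(M)$, then $M\preceq I$, and so $M\preceq\Psi^l(I)$ for all $l$. Hence $M\preceq M^*+P_{\mathcal G^\perp}$. Applying $G_0$ finishes the proof. ∎

**Lemma A2 (What Krylov Spaces Recover)** In (8), call a *word* any vector obtained from a column of $X_*$ by a product of the matrices $X_b$ and $X_b'$. For each $l$ there is an $n_0\times q$ matrix $\hat F_l$, whose columns are fixed finite linear combinations of words, such that $F_0'\hat F_l$ and $\hat F_l'\hat F_l$ converge in probability to $\Gamma_l$.

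**Proof:** Write $F_b=E_b(F_b'F_b)^{1/2}$, where $E_b$ has orthonormal columns. I build a forest of vectors. Its roots in $\mathbb R^N$ are the columns of $U$ and $Z_*$, and its roots in $\mathbb R^{n_b}$ are the columns of $E_b$. Children are defined as follows.

- A node $f\in\mathbb R^{n_b}$ has one child $\mathsf L_bf\in\mathbb R^N$. It equals $Z_bf-\rho_b^{-1/2}u$ if $f=\mathsf R_bu$, and $Z_bf$ if $f$ is a root.
- A node $u\in\mathbb R^N$ has a child $\mathsf R_bu\in\mathbb R^{n_b}$ for each $b$. It equals $\rho_b^{1/2}(Z_b'u-f)$ if $u=\mathsf L_bf$, and $\rho_b^{1/2}Z_b'u$ otherwise.

I claim that, up to any fixed depth, the nodes in each space are asymptotically orthonormal. This holds for the roots. Process the nodes one at a time by creating their children, and suppose the claim holds for those created so far.

Let $f\in\mathbb R^{n_b}$ be the next node. Let $P$ and $\tilde P$ project onto the processed nodes in $\mathbb R^N$ and $\mathbb R^{n_b}$. Given the past, $PZ_b$ and $Z_b\tilde P$ are known. The remainder $(I-P)Z_b(I-\tilde P)$ is distributed as $(I-P)\tilde Z(I-\tilde P)$ for an independent copy $\tilde Z$. Since $\tilde Pf=o_p(1)$, $\|Z_b\|=O_p(1)$ and $P$ has bounded rank,
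$$Z_bf=PZ_bf+\tilde Zf+o_p(1).$$
For a processed node $u$, the vector $Z_b'u$ equals $\rho_b^{-1/2}\mathsf R_bu$ plus either zero or a processed node. So $u'Z_bf\overset p\to\rho_b^{-1/2}1\{f=\mathsf R_bu\}$. It follows that $\mathsf L_bf=\tilde Zf+o_p(1)$, which is asymptotically a unit vector orthogonal to all earlier nodes. The argument for a node $u\in\mathbb R^N$ is the same, using $\|\tilde Z'u\|^2\overset p\to1/\rho_b$. This proves the claim.

Limits of inner products among words and roots can thus be computed in a model where the nodes are exactly orthonormal and $F_b=E_b\Sigma_b^{1/2}$. There, $\mathsf L_b$ and $\mathsf R_b$ extend to linear isometries whose ranges are orthogonal to the roots. The ranges of $\mathsf L_0$ and $\mathsf L_1$ are also orthogonal to each other. Put
$$\tilde{\mathsf L}_b=UF_b'+\mathsf L_b,\qquad\tilde{\mathsf R}_b=F_bU'+\rho_b^{-1/2}\mathsf R_b.$$
Then $X_b=\tilde{\mathsf L}_b+\rho_b^{-1/2}\mathsf R_b'$ and $X_b'=\tilde{\mathsf R}_b+\mathsf L_b'$. Define subspaces by $\mathcal U^0=\{0\}$ and
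$$\mathcal F_b^l=\tilde{\mathsf R}_b\,\mathcal U^l,\qquad\mathcal U^{l+1}=\operatorname{range}(X_*)+\tilde{\mathsf L}_0\mathcal F_0^l+\tilde{\mathsf L}_1\mathcal F_1^l.$$
We have $\mathsf R_b'\mathcal F_b^l\subseteq\mathcal U^l$ and $\mathsf L_b'\mathcal U^{l+1}\subseteq\mathcal F_b^l$. By induction, all these spaces consist of linear combinations of words.

Let $M_l=U'P_{\mathcal U^l}U$. Take an orthonormal basis $H$ of $\mathcal U^l$ and put $A=U'H$, so that $AA'=M_l$. The space $\mathcal F_b^l$ is spanned by $F_bA+\rho_b^{-1/2}\mathsf R_bH$. Hence
$$F_b'P_{\mathcal F_b^l}F_b=\Sigma_bA(A'\Sigma_bA+\rho_b^{-1}I)^{-1}A'\Sigma_b=G_b(M_l).$$
Using orthonormal bases of the $\mathcal F_b^l$, the space $\mathcal U^{l+1}$ is spanned by $UK+\tilde H$. Here $\tilde H$ has orthonormal columns orthogonal to $U$, and $KK'=\Delta+G_0(M_l)+G_1(M_l)$. Therefore $M_{l+1}=K(K'K+I)^{-1}K'=\Psi(M_l)$. Take $\hat F_l$ to be the combination of words that represents $P_{\mathcal F_0^l}F_0$. ∎

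Below, $\zeta$ denotes an independent standard Gaussian vector and $\mathcal L$ denotes a law.

**Lemma A3 (Gaussian Approximation after Side Information)** Let $\Xi$ be a square-integrable random matrix and let $\mathcal D$ be any data. Independently, let $s$ be uniform on $[0,\bar s]$ and let $H$ have independent $N(0,1)$ entries. Put $\mathcal D^+=(\mathcal D,s,\sqrt s\,\Xi+H)$ and $\hat\Xi=E[\Xi\mid\mathcal D^+]$. For any fixed vector $m$,
$$E\,\mathrm{KL}\big(\mathcal L(\Xi m+\zeta\mid\mathcal D^+)\,\big\|\,N(\hat\Xi m,I)\big)\le\frac{\|m\|^4E\|\Xi\|_F^2}{2\bar s}.$$

**Proof:** For a square-integrable random vector $x$, let $\operatorname{mmse}(t)=E\|x-E[x\mid\sqrt tx+\zeta]\|^2$. Guo, Shamai and Verdú (2005) show that the mutual information between $x$ and $x+\zeta$ is $\frac12\int_0^1\operatorname{mmse}(t)\,dt$. This information plus $\mathrm{KL}(\mathcal L(x+\zeta)\|N(Ex,I))$ equals $\frac12\operatorname{mmse}(0)$. Hence
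$$\mathrm{KL}\big(\mathcal L(x+\zeta)\,\|\,N(Ex,I)\big)=\frac12\int_0^1\big[\operatorname{mmse}(0)-\operatorname{mmse}(t)\big]dt.$$
Apply this to $x=\Xi m$ given $\mathcal D^+$.

Let $\phi(s)=E[\|\Xi-\hat\Xi\|_F^2\mid s]$. For $t\le1$, the observation $\sqrt t\,\Xi m+\zeta$ can be simulated from $\|m\|\Xi+\tilde H$, where $\tilde H$ is an independent copy of $H$. Adding the latter observation is equivalent to raising $s$ by $\|m\|^2$. So given $s$, the expected integrand is at most $\|m\|^2[\phi(s)-\phi(s+\|m\|^2)]$. Finally,
$$\int_0^{\bar s}\big[\phi(s)-\phi(s+\|m\|^2)\big]ds\le\|m\|^2E\|\Xi\|_F^2.\qquad∎$$

**Lemma A4 (Nothing More Can Be Recovered)** In (8), let $U=\sqrt{J/N}\,E$ with $J-N$ fixed, and let $F_b=E_b\Sigma_{b,J}^{1/2}$ with nonrandom $\Sigma_{b,J}\to\Sigma_b$. Suppose $E$, $E_0$ and $E_1$ are independent and uniformly distributed over matrices with orthonormal columns. Write $\mathcal D=(X_*,X_0,X_1)$. For each $m\in\mathcal G$ there is a function $\xi$ of $\mathcal D$ such that $\|\xi\|^2\overset p\to m'\Gamma m$ and
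$$E\,\mathrm{TV}\big(\mathcal L(F_0m+\zeta\mid\mathcal D),\,N(\xi,I)\big)\to0.$$

**Proof:** Steps 1 and 2 use a Gaussian prior instead. Under it, the rows of $U$ are independent $N(0,I/N)$ and the rows of $F_b$ are independent $N(0,\Sigma_{b,J}/n_b)$. Step 3 returns to the stated prior.

*Step 1: bounding the posterior information.* Let $\mathbf F$ stack $F_0$ and $F_1$. Add independent side information on $\mathbf F$ and on $U$ as in Lemma A3, with levels $s$ and $s'$ uniform on $[0,\sqrt N]$. Call the enlarged data $\mathcal D^+$, and let $\hat U$ and $\hat{\mathbf F}_b$ be the posterior means of $U$ and $F_b$. Let $(M,Q_0,Q_1)$ be any limit point of the expectations of
$$\hat U'\hat U,\qquad\hat{\mathbf F}_0'\hat{\mathbf F}_0,\qquad\hat{\mathbf F}_1'\hat{\mathbf F}_1.$$

Let $\mu\sim N(0,I)$ be $\sqrt N$ times the first row of $U$. By exchangeability, its expected posterior covariance tends to $I-M$ along the chosen subsequence. The observations that involve $\mu$ are $\mathbf F\mu$, $D\mu$ and $\sqrt{s'/N}\mu$, each with standard Gaussian noise. Let $\mathbf F^-$ be the posterior mean of $\mathbf F$ given all the other data. The vector $\mu$ is independent of $\mathbf F$ and those data.

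Apply Lemma A3 conditionally on $\mu$, and then Pinsker's inequality. This shows that replacing $\mathbf F\mu$ by $\mathbf F^-\mu$ changes the joint law of $(\mu,\mathcal D^+)$ by $o(1)$ in total variation. It therefore changes the minimum mean squared error for any fixed linear function of $\mu$ by $o(1)$. To see this, truncate the target and the estimator at a large constant; the target has the same Gaussian law in both experiments.

After the replacement, the posterior of $\mu$ is Gaussian with covariance
$$\big(I+D'D+(s'/N)I+\mathbf F^{-\prime}\mathbf F^-\big)^{-1}.$$
Matrix inversion is convex. Also, the conditional Jensen inequality bounds the expectation of $\mathbf F^{-\prime}\mathbf F^-$ by that of $\hat{\mathbf F}_0'\hat{\mathbf F}_0+\hat{\mathbf F}_1'\hat{\mathbf F}_1$. Therefore
$$I-M\succeq(I+\Delta+Q_0+Q_1)^{-1}.$$

Next let $\varphi\sim N(0,\Sigma_{b,J})$ be $\sqrt{n_b}$ times a row of $F_b$. Its expected posterior covariance tends to $\Sigma_b-Q_b$. It is observed through $\sqrt{N/n_b}\,U\varphi$ and $\sqrt{s/n_b}\,\varphi$, with standard Gaussian noise. As above, replace $U$ by its posterior mean $U^-$ given the other data. The observations then have precision $(N/n_b)U^{-\prime}U^-+(s/n_b)I$, where $s/n_b\to0$. Concavity and monotonicity of $G_b$ give $Q_b\preceq G_b(M)$.

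Together these inequalities give $M\preceq\Psi(M)$. By Lemma A1, $m'Q_0m\le m'\Gamma m$. Since the limit point was arbitrary,
$$\limsup E\|\hat{\mathbf F}_0m\|^2\le m'\Gamma m.\tag{11}$$

*Step 2: identifying the posterior mean.* Let $\xi=\hat F_lm$ from Lemma A2, with $l\to\infty$ slowly enough that $\|\xi\|^2$ and $\xi'F_0m$ converge in probability to $m'\Gamma m$. Set $\xi$ to zero when $\|\xi\|^2>m'\Gamma m+1$. Both limits then also hold in mean. By (11),
$$E\|\hat{\mathbf F}_0m-\xi\|^2=E\|\hat{\mathbf F}_0m\|^2-2E[\xi'F_0m]+E\|\xi\|^2\to0.$$
Put $y=F_0m-\xi$. By Lemma A3, the expected total variation distance between $\mathcal L(y+\zeta\mid\mathcal D^+)$ and $N(0,I)$ tends to zero.

Let $u$ be any uniformly bounded vector computed from $\mathcal D$ and independent randomization. Comparing conditional characteristic functions gives $E\exp(\mathrm it\,u'y)\to1$ for every $t$. Thus
$$u'y\overset p\to0\quad\text{for every such }u.\tag{12}$$

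*Step 3: returning to the stated prior.* Couple the two priors by taking $E$ and $E_b$ to be the polar factors of the underlying standard Gaussian matrices. The two versions of $U$ then differ by $O_p(N^{-1/2})$ in Frobenius norm, and so do the two versions of each $F_b$. The noise in (8) has standard deviation $N^{-1/2}$. So given the latent variables, the two laws of $\mathcal D$ are Gaussian shifts at distance $O_p(1)$.

The two joint laws of the latent variables and $\mathcal D$ are therefore contiguous. Hence (12) and $\|\xi\|^2\overset p\to m'\Gamma m$ hold under the stated prior as well.

Under that prior, $y$ is uniformly bounded. Let $\tilde y$ be an independent draw from its posterior given $\mathcal D$. This draw is an admissible $u$ in (12). By bounded convergence,
$$E\,\chi^2\big(\mathcal L(y+\zeta\mid\mathcal D)\,\big\|\,N(0,I)\big)=E\exp(\tilde y'y)-1\to0.$$
This implies the total variation claim. ∎
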